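\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Ci}{\mathbb{C}_\infty}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title[Multizeta values at a non-rational infinite place]{Shuffle relations and linear independence of multizeta values at a non-rational infinite place}
\author{Claude}
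\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11M38; Secondary 11J93, 11M32}

\begin{abstract}
Multizeta values in positive characteristic are attached to a curve over a finite field and a place at infinity. Thakur showed that they satisfy shuffle relations when this place is rational. In this paper we treat all the other places, on curves of any genus. We prove that the multizeta values, summed over the elements of sign one, are then linearly independent over the algebraic closure of the function field. Hence those of weight $w$ span a space of dimension $2^{w-1}$. We also prove that their span is closed under multiplication only if the place is rational. As a further application, we find all algebraic relations among the values of depth one.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-1}

We write $\N$ for the set of positive integers, $\N_0$ for $\N\cup\{0\}$, and $\F_q$ for the field with $q$ elements, of characteristic $p$. Let $K$ be the function field of a smooth projective geometrically connected curve $\cX$ of genus $g$ over $\F_q$. Let $\infty$ be a place of degree $\delta$, put $Q=q^\delta$, and let $A\subset K$ be the ring of functions regular outside $\infty$. Fix a uniformizer $\pi\in K$ at $\infty$, so that the completion is $K_\infty=\F_Q((\pi))$. For $a\in K_\infty^\times$, let $v(a)$ be its order and $\sgn a\in\F_Q^\times$ its leading coefficient. Let $\Ci$ be the completion of an algebraic closure of $K_\infty$, and $\Kb$ the algebraic closure of $K$ in $\Ci$.

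For $n\in\N_0$, $s\in\F_Q^\times$ and $k\in\N$, put
\[
A_{n,s}=\{a\in A \mid v(a)=-n,\ \sgn a=s\},\qquad S_{n,s}(k)=\sum_{a\in A_{n,s}}\frac1{a^k},
\]
and define
\begin{equation}\label{1-1}
\zeta(k_1,\ldots,k_l;s_1,\ldots,s_l)=\sum_{n_1>\cdots>n_l\ge0}S_{n_1,s_1}(k_1)\cdots S_{n_l,s_l}(k_l)\in K_\infty .
\end{equation}
When all $s_i$ equal $1$, this is the multizeta value (MZV) $\zeta(k_1,\ldots,k_l)$ of Thakur \cite{T04}, of depth $l$ and weight $k_1+\cdots+k_l$. Let $\cZ_w$ be the $K$-span of the $2^{w-1}$ MZVs of weight $w$. The two basic problems on these spaces are the following.
\begin{itemize}
\item[(P)] Is a product of MZVs always a linear combination of MZVs?
\item[(D)] What is the dimension of $\cZ_w$, and which MZVs form a basis?
\end{itemize}

Thakur \cite{T10} answered (P) affirmatively for $\delta=1$, in any genus. His shuffle relations have coefficients in $\F_p$, and Chen \cite{Chen} gave an explicit formula for the product of two values of depth one. Problem (D) is the counterpart of the conjectures of Zagier and Hoffman. For $A=\F_q[\theta]$, Anderson and Thakur \cite{AT} realized MZVs as periods, and Chang \cite{Ch} showed that different weights are independent. The dimension was predicted by Todd \cite{To}. Ngo Dac \cite{ND} proved the upper bound, and the equality was obtained by Chang, Chen and Mishiba \cite{CCM} and by Im, Kim, Le, Ngo Dac and Pham \cite{IKLNP}. In this case $\dim\cZ_w<2^{w-1}$ as soon as $w\ge q$. In positive genus, Lara Rodr\'iguez and Thakur \cite{LT} found linear relations for rings of class number one.

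All these works assume that $\delta=1$. To our knowledge, neither (P) nor (D) has been answered for any ring with $\delta\ge2$. One simple product shows what changes. By a partial fraction decomposition we will obtain, in Section \ref{sec-3},
\begin{equation}\label{1-2}
\zeta(1)\zeta(q)=\zeta(1,q)+\zeta(q,1)+\zeta(q+1)+\sum_{s\in\F_Q^\times/\F_q^\times}\zeta(2,q-1;1,s).
\end{equation}
If $\delta=1$, this is one of Thakur's relations. If $\delta\ge2$, the last sum involves other signs, and one may ask whether further relations bring it back to MZVs.

The aim of this paper is to solve (P) and (D) for every $A$ with $\delta\ge2$. We will show that the last sum in \eqref{1-2} cannot be brought back, and that there is no linear relation among MZVs at all.

In Section \ref{sec-2}, we state these results (Theorems \ref{T-2-1} and \ref{T-2-2}) and a general criterion from which they follow (Theorem \ref{T-2-4}).

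In Section \ref{sec-3}, we carry out the elementary computations. They include a congruence, modulo a principal prime, which changes the sign in a power sum.

In Section \ref{sec-4}, we interpolate the power sums by solutions of Mahler equations.

In Section \ref{sec-5}, we prove the main results. The key point is that, by the congruence, a telescoping sum must have essentially the same value for all signs.

In Section \ref{sec-6}, we comment on the limits of the results.

\section{Main results}\label{sec-2}

Call a subset $T\subset\F_Q^\times$ \emph{proper} if the map $T\to\F_Q^\times/\F_q^\times$ is injective but not surjective. The set $\{1\}$ is proper exactly when $\delta\ge2$.

\begin{theorem}\label{T-2-1}
Let $\delta\ge2$, and let $T$ be proper. Then $1$ and the values
\[
\zeta(k_1,\ldots,k_l;s_1,\ldots,s_l)\qquad(l\in\N,\ k_i\in\N,\ s_i\in T)
\]
are linearly independent over $\Kb$. In particular, all MZVs are linearly independent over $\Kb$, and $\dim_K\cZ_w=2^{w-1}$ for every $w\in\N$.
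\end{theorem}

\begin{theorem}\label{T-2-2}
If $\delta\ge2$, then $\zeta(1)\zeta(q)$ is not a $\Kb$-linear combination of $1$ and MZVs. Consequently, over any field between $\F_p$ and $\Kb$, the span of the MZVs is closed under multiplication if and only if $\delta=1$.
\end{theorem}

The ``if'' part of the last assertion is Thakur's theorem \cite{T10}. Next, put
\[
\beta=\sum_{0\ne a\in A}a^{1-q}.
\]

\begin{theorem}\label{T-2-3}
Let $\delta\ge2$, and let $T$ be proper. Then $\beta$ and the values $\zeta(k;s)$, where $p\nmid k$ and $s\in T$, are algebraically independent over $\Kb$.
\end{theorem}

Thus the relations $\zeta(pk)=\zeta(k)^p$ generate all algebraic relations among the $\zeta(k)$. For $\F_q[\theta]$ the Euler--Carlitz relations must be added (Chang and Yu \cite{CY}; see Green and Ngo Dac \cite{GN} for elliptic curves).

To state the criterion, we put $W_n=\{a\in A\mid v(a)>-n\}$ and
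\begin{equation}\label{2-1}
x_{n,s}=S_{n,s}(1),\qquad e_n(t)=t\prod_{0\ne b\in W_n}\Bigl(1-\frac tb\Bigr)=\sum_{i\ge0}\alpha_{n,i}t^{q^i}.
\end{equation}
Take indeterminates $X_s$ $(s\in\F_Q^\times)$ of weight $1$ and $Y_i$ $(i\in\N)$ of weight $q^i-1$. A \emph{letter} of weight $k$ is a polynomial $r\in\Kb[X_s,Y_i]$ which is homogeneous of weight $k$ and lies in the ideal generated by the $X_s$. We write $r(n)$ for its value at $X_s=x_{n,s}$, $Y_i=\alpha_{n,i}$. Lemma \ref{L-3-1} below shows that $r(n)\to0$. Hence for a word $\mathbf w=r_1\cdots r_l$ we can define
\[
Z(\mathbf w)=\sum_{n_1>\cdots>n_l\ge0}r_1(n_1)\cdots r_l(n_l),\qquad Z(\emptyset)=1 .
\]
The total weight of $\mathbf w$ is denoted by $|\mathbf w|$.

For $c\in\F_Q^\times$, let $r^c$ be the letter obtained from $r$ by the substitution $X_s\mapsto X_{cs}$. We call $r$ \emph{balanced} if $Z(r^c)^{q-1}$ does not depend on $c$.

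\begin{theorem}\label{T-2-4}
Let $\delta\ge2$, and let $r_1,\ldots,r_N$ be letters. Assume that no non-trivial $\Kb$-linear combination of those $r_i$ which have a given weight is balanced. Then the values $Z(\mathbf w)$, where $\mathbf w$ runs over all words in $r_1,\ldots,r_N$, are linearly independent over $\Kb$.
\end{theorem}

\section{Partial fractions and power sums}\label{sec-3}

The polynomial $e_n$ is $\F_q$-linear and has derivative $1$. Therefore
\begin{equation}\label{3-1}
\frac1{e_n(t)}=\sum_{b\in W_n}\frac1{t+b}.
\end{equation}
The set $A_{n,s}$ is empty or a coset $a+W_n$, and by the Riemann--Roch theorem it is non-empty for large $n$. In the non-empty case \eqref{3-1} gives $x_{n,s}=1/e_n(a)$. Replacing $t$ by $a-t$, we obtain
\begin{equation}\label{3-2}
\sum_{k\ge1}S_{n,s}(k)t^{k-1}=\frac{x_{n,s}}{1-x_{n,s}e_n(t)},
\end{equation}
which also holds in the empty case. Hence $S_{n,s}(k)=G_{k,s}(n)$, where $G_{k,s}$ is the letter of weight $k$ defined by
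\[
\sum_{k\ge1}G_{k,s}t^{k-1}=\frac{X_s}{1-X_s(t+Y_1t^q+Y_2t^{q^2}+\cdots)} .
\]
These are the Goss polynomials (see \cite{Go,T04}). So the values \eqref{1-1} are of the form $Z(\mathbf w)$. The first cases are
\begin{equation}\label{3-3}
G_{k,s}=X_s^k\quad(k\le q),\qquad G_{q+1,s}=X_s^{q+1}+X_s^2Y_1 .
\end{equation}
Expanding \eqref{3-1} at $t=0$, we also find
\begin{equation}\label{3-4}
\alpha_{n,1}=\sum_{0\ne b\in W_n}b^{1-q}=-\sum_{m<n}\ \sum_{s\in\F_Q^\times/\F_q^\times}S_{m,s}(q-1).
\end{equation}
Now \eqref{1-2} follows from \eqref{3-3}, \eqref{3-4} and the decomposition
\begin{equation}\label{3-5}
\zeta(1)\zeta(q)=\zeta(1,q)+\zeta(q,1)+Z(X_1^{q+1}).
\end{equation}

From here to the end of Section \ref{sec-5} we assume $\delta\ge2$. We write $a\sim b$ if $|a/b-1|<1$.

\begin{lemma}\label{L-3-1}
{\rm(i)} We have $|\alpha_{n,i}|\le1$, $\alpha_{0,1}=0$, and $\alpha_{n,1}\sim-1$ for $n\ge1$. Moreover $\alpha_{n,1}\to\beta\ne0$.

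{\rm(ii)} There are $\lambda_n\in K^\times$, with $1=|\lambda_0|>|\lambda_1|>\cdots\to0$, such that $x_{n,s}\sim\lambda_ns^{-\#W_n}$ whenever $A_{n,s}\ne\emptyset$.
\end{lemma}

\begin{proof}
We have $e_0(t)=t$, and $e_n(t)\equiv t-t^q$ modulo $\pi$ for $n\ge1$. Together with \eqref{3-4}, this gives (i). If $a\in A_{n,s}$ and $0\neq b\in W_n$, then $a\sim s\pi^{-n}$ and $1-a/b\sim-a/b$. Hence (ii) holds with $\lambda_n=\pi^n\prod_{0\ne b\in W_n}(-\pi^nb)$.
\end{proof}

\begin{lemma}\label{L-3-2}
The following letters are not balanced:
\begin{itemize}
\item[(i)] $r=\sum_{s\in T}a_sG_{k,s}$, where $T$ is proper and the $a_s\in\Kb$ are not all zero;
\item[(ii)] $r=aX_1^{q+1}+bX_1^2Y_1$, where $a,b\in\Kb$ are not both zero.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $Z(r^c)=\sum_sa_s\zeta(k;cs)$. Here $|\zeta(k;s)|=1$ for $s\in\F_q^\times$, and $|\zeta(k;s)|<1$ otherwise. Choose $s_0$ with $|a_{s_0}|$ maximal. Then $|Z(r^c)|=|a_{s_0}|$ for $c=s_0^{-1}$, whereas $|Z(r^c)|<|a_{s_0}|$ for $c^{-1}\notin\F_q^\times T$.

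(ii) If $|b|\le|a|$, Lemma \ref{L-3-1} gives $|Z(r)|=|a|$ and $|Z(r^c)|<|a|$ for $c\notin\F_q$. Now let $|b|>|a|$. For $c\notin\F_q$, let $n(c)\ge1$ be the least $n$ with $A_{n,c}\neq\emptyset$. By Lemma \ref{L-3-1},
\[
Z(r^c)\sim-b\,\lambda_{n(c)}^2\,c^{-2\#W_{n(c)}} .
\]
Suppose that $r$ is balanced. Comparing absolute values, we see that $n(c)$ is constant. Since $\#W_{n(c)}$ is a power of $p$, it follows that $c^{2(q-1)}$ is constant on $\F_Q\setminus\F_q$. This set has at least $q(q-1)$ elements. But a fibre of $c\mapsto c^{2(q-1)}$ has at most $2(q-1)$ elements, and at most $q-1$ if $q$ is even. This is a contradiction.
\end{proof}

Next we turn to finite primes.

\begin{lemma}\label{L-3-3}
Let $\varpi\in A$ generate a non-zero prime ideal $\mathfrak p$, and put $D=-v(\varpi)$ and $c=(\sgn\varpi)^{-1}$. For $-D\le n<D$, the congruences
\[
\varpi x_{n+D,s}\equiv x_{n,cs},\qquad \varpi^{q^i-1}\alpha_{n+D,i}\equiv\alpha_{n,i}\quad(i\in\N)
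\]
hold modulo $\mathfrak p$ in the local ring $A_{\mathfrak p}$. The right-hand sides are read as $0$ if $n<0$.
\end{lemma}

\begin{proof}
Let $0\ne a\in A$ with $-v(a)<2D$. If $a\notin\mathfrak p$, then $\varpi/a\equiv0$. Otherwise $a=\varpi b$ with $b\in A\setminus\mathfrak p$, and $\varpi/a=1/b$. In that case $v(b)=v(a)+D$ and $\sgn b=c\sgn a$. Apply this to each term of $\varpi x_{n+D,s}$ and to each factor of $\varpi^{-1}e_{n+D}(\varpi t)$.
\end{proof}

\begin{lemma}\label{L-3-4}
Let $L\subset\Kb$ be a finite Galois extension of $K$, and let $I$ be the inertia group at the place given by $L\subset\Ci$. For each $c\in\F_Q^\times$, there are $\gamma\in I$ and infinitely many primes $\mathfrak P$ of $L$ with the following properties: $\mathfrak P\cap A=\varpi A$ with $\sgn\varpi=c^{-1}$, and
\[
b^{Q^D}\equiv\gamma(b)\pmod{\mathfrak P}\qquad(D=-v(\varpi))
\]
for all $\mathfrak P$-integral $b\in L$.
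\end{lemma}

\begin{proof}
Let $H^+$ be the narrow Hilbert class field of $(A,\sgn)$ (see \cite{Ha}, \cite[Chapter 7]{Go}). The Artin map identifies $\mathrm{Gal}(H^+/K)$ with the group of fractional ideals modulo the principal ones having a generator of sign $1$. The inertia group at $\infty$ corresponds to the classes of all principal ideals.

We may assume $L\supset H^+$. Choose $\gamma\in I$ lying over the class of the principal ideals with a generator of sign $c^{-1}$. By the Chebotarev density theorem \cite[Chapter 9]{Ro}, infinitely many $\mathfrak P$ have Frobenius element $\gamma$. They have the required properties, because $\#(A/\varpi A)=Q^D$.
\end{proof}

\section{Interpolation of power sums}\label{sec-4}

In this section we identify sequences which agree for all large $n$. We call a sequence \emph{rational} if, on each residue class modulo some positive integer, it is given for large $n$ by an expression
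\begin{equation}\label{4-1}
\sum_ia_ib_i^{Q^n}\Big/\sum_ia_i'b_i^{Q^n}\qquad(a_i,a_i',b_i\in\Kb)
\end{equation}
with finite sums and non-zero denominator. Rational sequences form a ring, in which one may divide by any sequence with finitely many zeros.

A \emph{chart} is a pair $(h,\tau)$ with $h\in\N$, $\tau\in\Kb$, $0<|\tau|<1$ and $K\subset\F_d((\tau))$, where $d=Q^h$. We put $z_m=\tau^{d^m}$. We use three subfields $\cF\subset\cA\subset\cM$ of $\Kb((z))$:
\begin{itemize}
\item $\cF$ is generated over $\Kb$ by the series in $\F_d((z))$ algebraic over $\F_d(z)$;
\item $\cA$ consists of all series algebraic over $\Kb(z)$;
\item $\cM$ consists of the series which converge in a punctured disc of $\Ci$ and whose coefficients lie in some finite extension of $K$.
\end{itemize}
The extension $\cA/\Kb(z)$ is separable, and $\cA\subset\cM$ by Hensel's lemma.

For $f=(f_0,\ldots,f_{h-1})$ in the product ring $\cM^h$, we set
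\[
f[hm+j]=f_j(z_m)\quad(0\le j<h),\qquad \sigma f=(f_1,\ldots,f_{h-1},f_0(z^d)).
\]
Then $(\sigma f)[n]=f[n+1]$. A non-zero element of $\cM$ has no zeros in a small punctured disc, so $f$ is determined by the sequence $f[n]$. The elements fixed by $\sigma$ are the constants in $\Kb$.

\begin{lemma}\label{L-4-1}
Any finitely many rational sequences are of the form $f[n]$, $f\in\cF^h$, in a suitable chart. This remains true if $h$ is replaced by a multiple or $\tau$ by a root. In particular, the set of zeros of a rational sequence is eventually periodic.
\end{lemma}

\begin{proof}
The $b_i$ in \eqref{4-1} generate a finite extension of $K_\infty$, which has a uniformizer $\tau\in\Kb$. Take $h$ divisible by all the moduli and such that $\F_d$ contains the residue field of this extension. Then $b_i^{Q^j}=B(\tau)$ for some $B\in\F_d((z))$. This series is algebraic, because $b_i$ is algebraic over $\F_d(\tau)$. Finally $b_i^{Q^{hm+j}}=B(z_m)$.
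\end{proof}

Put $u_n=x_{n,1}$, which is non-zero for large $n$. Results of the following type go back to Thakur \cite{T92} and Anderson \cite{An}. We give a direct proof of the form we need, using a shtuka function as in \cite{T93}.

\begin{prop}\label{P-4-2}
The sequences $u_{n+1}/u_n$, $x_{n,s}/u_n$ and $\alpha_{n,i}/u_n^{q^i-1}$ are rational.
\end{prop}

\begin{proof}
We work on $\cX$ over $\Kb$. The twist of a point, divisor or function by the $q^m$-th power map of $\Kb$ is denoted by ${}^{(m)}$. Let $\xi\in\cX(\Kb)$ be the point with $a(\xi)=a$ for all $a\in A$, so that $a(\xi^{(i)})=a^{q^i}$. Write $\infty=\infty_0+\cdots+\infty_{\delta-1}$, where a function with residue class $s\in\F_Q$ at $\infty$ has value $s^{q^j}$ at $\infty_j$.

First we express \eqref{2-1} by residues. Let $n$ be large, and put $\nu=\dim W_n=(n-1)\delta+1-g$. By the Riemann--Roch theorem there is a differential $\omega_n\ne0$ with
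\begin{equation}\label{4-2}
\dv\omega_n\ge(n-1)\infty-\sum_{i=0}^{\nu}\xi^{(i)} .
\end{equation}
Put $\rho_{n,i}=\Res_{\xi^{(i)}}\omega_n$. These residues are not all zero, since $(n-1)\delta>2g-2$. By the residue theorem, $\sum_i\rho_{n,i}t^{q^i}$ vanishes on $W_n$. It is therefore a non-zero multiple of $e_n(t)$. Hence $\omega_n$ is unique up to a scalar, and $\rho_{n,0}\neq 0$. Applying the residue theorem to $a\omega_n$ with $a\in A_{n,s}$, we obtain
\begin{equation}\label{4-3}
\alpha_{n,i}=\frac{\rho_{n,i}}{\rho_{n,0}},\qquad
\frac{\rho_{n,0}}{x_{n,s}}=-\sum_{j=0}^{\delta-1}s^{q^j}\Res_{\infty_j}(\pi^{-n}\omega_n).
\end{equation}

Next, Lang's theorem for the Jacobian gives a divisor $V$ and a function $f$ with
\[
\dv f=V^{(1)}-V+\xi-\infty_0 .
\]
We may assume that $V$ is effective and reduced, and that it contains neither a point of $\cX(\overline{\F}_q)$ nor a twist of $\xi$. Indeed, after adding a multiple of $\infty$, the divisor $V$ is very ample. So it is linearly equivalent to the fibres of a separating function $\varphi$. The finite branch values of $\varphi$, and its finite values at the excluded points, lie in the perfect closure of a finite extension of $\overline{\F}_qK$. We take for $V$ the fibre over an element of $\Kb$ outside this field.

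Put $F_n=\prod_{m=0}^{n\delta-1}f^{(m)}$ and $V'=V+\sum_{m=1}^{\delta+g-2}\xi^{(-m)}$. For $\eta_n=F_n\omega_n$, condition \eqref{4-2} becomes
\[
\dv\eta_n\ge (V')^{(n\delta)}-V-\infty .
\]
The twists of a point $P$ of $V'$ are pairwise distinct, so $P^{(n\delta)}$ eventually avoids any fixed finite set. Let $\{\phi_l\,d\pi\}$ be a basis of the differentials with divisor $\ge-V-\infty$. Then $\eta_n=\sum_lc_{l,n}\phi_l\,d\pi$, where $(c_{l,n})_l$ spans the solution space of
\[
\sum_lc_{l,n}\phi_l(P^{(n\delta)})=0\qquad(P\in V').
\]
Every function $\phi$ is a quotient of elements of $\Kb\otimes_{\F_q}A$. Hence $\phi(P^{(n\delta)})$ and $\phi^{(n\delta)}(P)$ are rational sequences whenever $P\notin\cX(\overline{\F}_q)$. By Lemma \ref{L-4-1} and Cramer's rule, we can normalize $\omega_n$ so that all the $c_{l,n}$ are rational.

It remains to compute the residues. The value of $\pi F_1$ at $\infty_j$ is finite and non-zero; write it as $b_j^{Q-1}$. Then $(\pi^nF_n)(\infty_j)=b_j^{Q^n-1}$, and so
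\[
\Res_{\infty_j}(\pi^{-n}\omega_n)=b_j^{1-Q^n}\Res_{\infty_j}\eta_n
\]
is rational. Put $\ell_n=\prod_{m=1}^{n\delta-1}f^{(m)}(\xi)\in\Kb^\times$. The sequence $\ell_{n+1}/\ell_n$ is rational. Since $f^{(m)}(\xi^{(i)})=f^{(m-i)}(\xi)^{q^i}$, we have, for fixed $i\geq0$,
\[
\rho_{n,i}=\Res_{\xi^{(i)}}\Bigl(\frac{\eta_n}{ff^{(1)}\cdots f^{(i)}}\Bigr)\cdot
\Bigl(\frac1{\ell_n}\prod_{m=1}^{i}f^{(n\delta-m)}(\xi)\Bigr)^{q^i}.
\]
Thus $\ell_n^{q^i}\rho_{n,i}$ is rational. By \eqref{4-3}, so are $\ell_nx_{n,s}$ and $\ell_n^{q^i-1}\alpha_{n,i}$. The proposition follows.
\end{proof}

In each application only finitely many $Y_i$ occur. We fix $i_0\in\N$, and consider only letters in the $X_s$ and $Y_1,\ldots,Y_{i_0}$.

\begin{prop}\label{P-4-3}
There are a chart, a unit $U\in\cM^h$ and $C\in\Ci^\times$ such that:
\begin{itemize}
\item[(i)] $u_n=C\,U[n]$, and the sequences of Proposition \ref{P-4-2} with $i\le i_0$ come from $\cF^h$; in particular $\sigma U/U\in\cF^h$;
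\item[(ii)] $\beta\in\Kb^\times C^{q-1}$;
\item[(iii)] for each letter $r$ of weight $k$ there is $\hat r\in\cF^hU^k$, with components in $z\Kb[[z]]$, such that $r(n)=C^k\hat r[n]$;
\item[(iv)] the components of $U$ are transcendental over $\cA$.
\end{itemize}
\end{prop}

\begin{proof}
Take a chart for the sequences in (i). Then $u_{h(m+1)}/u_{hm}$ is the value at $z_m$ of a series $\kappa z^eE(z)\in\cF$, where $\kappa\in\Kb^\times$ and $E(0)=1$. Replacing $\tau$ by a root, we may assume that $d-1$ divides $e$. Put
\[
U_0(z)=z^{e/(d-1)}\prod_{i\ge0}E(z^{d^i})^{-1}\in\cM .
\]
Then $u_{hm}=C\kappa^mU_0(z_m)$ for some $C\neq0$ and all large $m$. Hence $\alpha_{hm,1}=(C\kappa^m)^{q-1}B(z_m)$ for some $B\in\cM$. This sequence tends to $\beta\ne0$, and $|z_m|$ decreases doubly exponentially. Therefore $B$ has order $0$, $\kappa^{q-1}=1$, and (ii) holds. We replace $h$ by $(q-1)h$, which removes the factor $\kappa^m$. We then define $U_j$ as $U_0$ times the series for $u_{hm+j}/u_{hm}$. This gives (i). Assertion (iii) follows from (i) and $r(n)\to0$.

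Suppose that (iv) fails. Then $U\in\cA^h$ and $C\in\Kb$. The sequence $\pi^{Q^n}$ comes from an element of $\cF^h$ with non-constant components. Hence there is a non-zero $H\in K[y,t]$ with $H(\pi^{Q^n},u_n)=0$ for all large $n$. It has positive degree in $t$; let $H_0(y)$ be its leading coefficient. Fix a large $n$ with $u_nH_0(\pi^{Q^n})\ne0$.

By Lemma \ref{L-3-4} there are infinitely many primes $\mathfrak p=\varpi A$ with $\sgn\varpi=1$. For almost all of them, $H$ has $\mathfrak p$-integral coefficients and $H_0(\pi^{Q^{n+D}})\equiv H_0(\pi^{Q^n})$ is a unit at $\mathfrak p$. Then $u_{n+D}$ is $\mathfrak p$-integral, and Lemma \ref{L-3-3} gives $u_n\equiv\varpi u_{n+D}\equiv0$. This contradicts $u_n\ne0$.
\end{proof}

\section{Proofs of main results}\label{sec-5}

We keep the chart of Proposition \ref{P-4-3}. Call a letter $r$ of weight $k$ \emph{exact} if
\begin{equation}\label{5-1}
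\hat r=\sigma(RU^k)-RU^k\qquad\text{for some }R\in\cA^h .
\end{equation}

\begin{prop}\label{P-5-1}
Every exact letter is balanced.
\end{prop}

\begin{proof}
First we show that the component $R_0$ lies in $\cF$. Summing the images of \eqref{5-1} under $1,\sigma,\ldots,\sigma^{h-1}$, we obtain
\[
R_0(z^d)=\frac{R_0(z)+b(z)}{a(z)},\qquad a=\frac{U_0(z^d)^k}{U_0(z)^k}\in\cF^\times,\quad b\in\cF .
\]
Let $M$ be the minimal polynomial of $R_0$ over $\cF$, of degree $\mu$ and discriminant $\Delta\ne0$. The substitution $z\mapsto z^d$ maps $\cF$ onto its subfield of $d$-th powers, over which $\cF$ is purely inseparable. Since $M$ is separable, its image under this substitution stays irreducible over $\cF$. So this image is the minimal polynomial of $(R_0+b)/a$. Comparing discriminants, we get $\Delta(z^d)=a^{-\mu(\mu-1)}\Delta(z)$. Thus $\Delta U_0^{k\mu(\mu-1)}$ is invariant under $z\mapsto z^d$, and hence constant. By Proposition \ref{P-4-3}(iv), we have $\mu=1$.

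Put $P_n(r)=\sum_{j<n}r(j)$. By \eqref{5-1}, there is $c_0\in\Kb$ with $P_n(r)=c_0+R[n]u_n^k$ for large $n$. Hence $(P_{hm}(r)-c_0)^{q-1}/\alpha_{hm,1}^k$ is the value at $z_m$ of an element of $\cF$. Therefore, for $m\ge m_0$, we can write
\begin{equation}\label{5-2}
(P_{hm}(r)-c_0)^{q-1}\sum_ia_i'b_i^{d^{m-m_0}}=\alpha_{hm,1}^k\sum_ia_ib_i^{d^{m-m_0}},
\end{equation}
where $a_i,a_i',b_i\in\Kb$ and the sum on the left is non-zero. By increasing $m_0$, we may assume that the $b_i$ are separable over $K$. Let $L$ be a finite Galois extension of $K$ containing them and $\F_d$.

Fix $c\in\F_Q^\times$, and take $\gamma$ and the primes $\mathfrak P$ from Lemma \ref{L-3-4}. Since $\gamma$ fixes $\F_d$, each $D$ is divisible by $h$. Extend the $\mathfrak P$ to a finite extension of $L$ which contains $c_0$, the $a_i$, the $a_i'$ and the coefficients of $r$. Fix $m\ge m_0$. For almost all $\mathfrak P$, Lemma \ref{L-3-3} gives
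\[
\varpi^k\bigl(P_{hm+D}(r)-c_0\bigr)\equiv P_{hm}(r^c),\qquad
\varpi^{q-1}\alpha_{hm+D,1}\equiv\alpha_{hm,1}\pmod{\mathfrak P}.
\]
We replace $m$ by $m+D/h$ in \eqref{5-2}, multiply by $\varpi^{k(q-1)}$, and reduce. This shows that
\begin{equation}\label{5-3}
P_{hm}(r^c)^{q-1}\sum_ia_i'\gamma(b_i)^{d^{m-m_0}}=\alpha_{hm,1}^k\sum_ia_i\gamma(b_i)^{d^{m-m_0}}
\end{equation}
holds modulo infinitely many primes. Hence it is an equality.

Finally we let $m\to\infty$. Write the completion of $L$ in $\Ci$ as $\F_{d^e}((\tau'))$, and write $b_i=B_i(\tau')$ with $B_i\in\F_{d^e}((z))$. As $\gamma$ lies in the inertia group, we have $\gamma(b_i)=B_i(\gamma(\tau'))$ and $|\gamma(\tau')|<1$. Put
\[
\Phi=\sum_ia_iB_i\Big/\sum_ia_i'B_i\in\cM,
\]
and restrict $m$ to $m\equiv m_0\pmod e$. By \eqref{5-2}, the values of $\Phi$ at $(\tau')^{d^{m-m_0}}$ tend to $(Z(r)-c_0)^{q-1}/\beta^k$. So $\Phi$ has no pole at $0$. By \eqref{5-3}, its values at $\gamma(\tau')^{d^{m-m_0}}$ tend to $Z(r^c)^{q-1}/\beta^k$. Therefore
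\[
Z(r^c)^{q-1}=\beta^k\Phi(0)=(Z(r)-c_0)^{q-1},
\]
which does not depend on $c$.
\end{proof}

For a word $\mathbf w=r_1\cdots r_l$, put
\[
T_{\mathbf w}=\sum_{n_1>\cdots>n_l\ge0}\sigma^{n_1}\hat r_1\cdots\sigma^{n_l}\hat r_l,\qquad T_\emptyset=1 .
\]
By Proposition \ref{P-4-3}(iii), this sum converges $z$-adically, and uniformly on a small disc. Thus $T_{\mathbf w}\in\cM^h$, and
\begin{gather}
T_{\mathbf wr}=\sigma T_{\mathbf wr}+\hat r\,\sigma T_{\mathbf w},\label{5-4}\\
\sum_{n_1>\cdots>n_l\ge n}r_1(n_1)\cdots r_l(n_l)=u_n^{|\mathbf w|}\,\bigl(U^{-|\mathbf w|}T_{\mathbf w}\bigr)[n]\label{5-5}
\end{gather}
for large $n$. Let $\cK=\cA(U_0)^h$. This is a $\sigma$-stable subring of $\cM^h$ containing $U$. The next argument is familiar for difference fields \cite{Ka} and for iterated integrals \cite{DDMS}.

\begin{lemma}\label{L-5-2}
Let $r_1,\ldots,r_N$ be as in Theorem \ref{T-2-4}. Then each of the following families is linearly independent over $\cK$:
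\begin{itemize}
\item[(i)] the $T_{\mathbf w}$, where $\mathbf w$ is a word in $r_1,\ldots,r_N$;
\item[(ii)] the monomials $T_{r_1}^{m_1}\cdots T_{r_N}^{m_N}$, where $0\le m_i<p$.
\end{itemize}
\end{lemma}

\begin{proof}
We first note that
\begin{equation}\label{5-6}
\sigma f-f=\sum_ic_i\hat r_i\quad(f\in\cK,\ c_i\in\Kb)\qquad\text{implies}\qquad c_1=\cdots=c_N=0 .
\end{equation}
Indeed, by Proposition \ref{P-4-3}(iv) we can expand $f$ as a formal Laurent series in $U$ over $\cA^h$. Since $\sigma U/U\in\cF^h$, the operator $\sigma$ acts termwise and preserves the degree in $U$. So the part of weight $k$ of $\sum c_ir_i$ is exact, and it is balanced by Proposition \ref{P-5-1}. The hypothesis now gives \eqref{5-6}.

(i) Order the words by length, and then lexicographically. Suppose that there is a non-trivial relation $\sum a_{\mathbf w}T_{\mathbf w}=0$, and choose one whose largest word $\mathbf w_0$ is minimal. By \eqref{5-4},
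\[
\sigma T_{\mathbf wr}=T_{\mathbf wr}-\hat r\,T_{\mathbf w}+(\text{a $\cK$-combination of words shorter than }\mathbf w).
\]
Hence the coefficients of $T_{\mathbf w_0}$, in the relations involving only words $\le\mathbf w_0$, form a non-zero $\sigma$-stable ideal of $\cK$. The ring $\cK$ is a product of fields which $\sigma$ permutes cyclically, so we may take $a_{\mathbf w_0}=1$. In particular $\mathbf w_0=\mathbf w'r_j$ is not empty.

Apply $\sigma-1$ to the relation. The result does not involve $\mathbf w_0$, so all its coefficients vanish. For the words $\mathbf w$ of the same length as $\mathbf w_0$, this says that $\sigma a_{\mathbf w}=a_{\mathbf w}$, that is, $a_{\mathbf w}\in\Kb$. For $\mathbf w'$ it says that
\[
\sigma a_{\mathbf w'}-a_{\mathbf w'}=\sum_ia_{\mathbf w'r_i}\hat r_i .
\]
This contradicts \eqref{5-6}.

(ii) Order the exponent vectors by degree, and then lexicographically, and use $\sigma T_{r_i}=T_{r_i}-\hat r_i$. As above, a minimal relation may be taken with leading coefficient $1$, and its coefficients of top degree are then constant. Let $\mathbf m+\mathbf e_j$ be the leading exponent, where the $\mathbf e_i$ are the unit vectors. We obtain
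\[
\sigma a_{\mathbf m}-a_{\mathbf m}=\sum_i(m_i+1)a_{\mathbf m+\mathbf e_i}\hat r_i .
\]
Since $0<m_j+1<p$, this again contradicts \eqref{5-6}.
\end{proof}

To pass from functions to values we use Mahler's method, which Denis \cite{De} applied to Carlitz logarithms. We need the following analogue of Nishioka's theorem.

\begin{theorem}[Fernandes \cite{Fe1}]\label{T-5-3}
Let $K'\subset\Ci$ be a finite extension of $\F_q(1/\pi)$, and let $d\ge2$. Let $\mathbf f=(f_1,\ldots,f_l)^{\mathsf T}$ be a vector of power series over $K'$, convergent near $0$, with $\mathbf f(z^d)=M(z)\mathbf f(z)$ for some $M\in\mathrm{GL}_l(K'(z))$. Let $\theta\in\Kb$, $0<|\theta|<1$, lie in the disc of convergence, and assume that no $\theta^{d^j}$ $(j\ge0)$ is a pole of $M$ or $M^{-1}$. Then
\[
\trdeg_{\Kb}\Kb(f_1(\theta),\ldots,f_l(\theta))=\trdeg_{\Kb(z)}\Kb(z,f_1,\ldots,f_l).
\]
\end{theorem}

The next lemma is a variant of the lifting theorems in \cite{AF,Fe2,NS}, adapted to systems with algebraic coefficients.

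\begin{lemma}\label{L-5-4}
Let $\mathbf f=(f_1,\ldots,f_l)^{\mathsf T}$ have entries in $\cM$ and satisfy $\mathbf f(z^d)=M(z)\mathbf f(z)$ with $M\in\mathrm{GL}_l(\cF)$. If the $f_i$ are linearly independent over $\cA$, then the $f_i(z_m)$ are linearly independent over $\Kb$ for all large $m$.
\end{lemma}

\begin{proof}
The entries of $M$ lie in a field $\Kb(z,B)$, where $B\in\F_d((z))$ is separable algebraic over $\F_d(z)$. Let $\mu$ be the degree of this field over $\Kb(z)$. By separability, both $(B^j)_{0\le j<\mu}$ and $(B^{dj})_{0\le j<\mu}$ are bases of it. Since $B(z^d)=B(z)^d$, the vector $(B^jf_i)_{i,j}$ satisfies a system with an invertible matrix over $\Kb(z)$. We multiply it by a power of $z$ to remove the poles at $0$. For large $m$, Theorem \ref{T-5-3} at $\theta=z_m$ then gives
\begin{equation}\label{5-7}
\trdeg_{\Kb}\Kb(\mathbf f(z_m))=\trdeg_{\cA}\cA(\mathbf f)=:\nu .
\end{equation}

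Let $\mathcal V\subset\mathbb A^l$ be the variety over $\cA$ defined by all polynomial relations among the $f_i$. It has dimension $\nu$. It is geometrically irreducible, because $\cA$ is algebraically closed in $\Kb((z))$. It is geometrically reduced, because $\Kb((z))$ is separable over $\cA$. By the hypothesis on the $f_i$, it therefore contains $l$ linearly independent geometric points.

The coefficients of a finite set of equations for $\mathcal V$ generate a domain $\cA_0\subset\cA$ over $\Kb[z]$. These equations define a family over the curve $\operatorname{Spec}\cA_0$. All but finitely many closed fibres are irreducible of dimension $\nu$ (see \cite[9.2.6, 9.7.7]{EGA}). By Chevalley's theorem, all but finitely many of them also contain $l$ linearly independent points.

For large $m$, evaluation at $z_m$ gives pairwise distinct closed points $\cA_0\to\Kb$, and $\mathbf f(z_m)$ is a $\Ci$-point of the corresponding fibre. By \eqref{5-7} it is a generic point of that fibre. Hence no non-zero linear form over $\Kb$ vanishes on it.
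\end{proof}

\begin{proof}[Proof of Theorem \ref{T-2-4}]
Consider the words of length at most $l$, and let $\mathbf t$ be the vector with entries $U^{-|\mathbf w|}T_{\mathbf w}$. By \eqref{5-4} and Proposition \ref{P-4-3}, we have $\mathbf t=M\,\sigma\mathbf t$ with an invertible triangular matrix $M$ over $\cF^h$. Iterating $h$ times and taking $0$-th components, we obtain a system as in Lemma \ref{L-5-4}. Its entries are linearly independent over $\cA$ by Lemma \ref{L-5-2}(i).

Hence, for $n=hm$ large, the tails \eqref{5-5} are linearly independent over $\Kb$. Now $Z(\mathbf w)$ is the tail of $\mathbf w$ plus a $\Kb$-linear combination of the tails of its proper prefixes. So the $Z(\mathbf w)$ are linearly independent as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-2-1}]
By Lemma \ref{L-3-2}(i), Theorem \ref{T-2-4} applies to the letters $G_{k,s}$ with $s\in T$ and $k\le w$, for any $w$.
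\end{proof}

\begin{proof}[Proof of Theorem \ref{T-2-2}]
For $w\ge q+1$, take the letters $G_{1,1},\ldots,G_{w,1}$ together with $X_1^{q+1}$. By \eqref{3-3} and Lemma \ref{L-3-2}, they satisfy the hypothesis of Theorem \ref{T-2-4}. Hence $Z(X_1^{q+1})$ is not a $\Kb$-linear combination of $1$ and MZVs. By \eqref{3-5}, the same is true of $\zeta(1)\zeta(q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-2-3}]
Let $r_1,\ldots,r_N$ be the letters $G_{k,s}$ with $s\in T$ and $k\le w$, now including the $k$ divisible by $p$. We have $\zeta(pk;s)=\zeta(k;s)^p$ and $\beta\in\Kb^\times C^{q-1}$. Writing exponents in base $p$, we see that it suffices to prove, for all $w$ and $J$, the linear independence of
\[
C^jZ(r_1)^{m_1}\cdots Z(r_N)^{m_N}\qquad(0\le j\le J,\ 0\le m_i<p).
\]
Consider the elements $U^{-j}\prod_i(U^{-|r_i|}T_{r_i})^{m_i}$. They satisfy an invertible triangular system over $\cF^h$. Their $0$-th components are linearly independent over $\cA$, by Lemma \ref{L-5-2}(ii) and Proposition \ref{P-4-3}(iv). By Lemma \ref{L-5-4}, their values at $n=hm$ are linearly independent over $\Kb$ for large $m$. Since $C=u_n/U[n]$, and since $Z(r_i)$ differs from the tail \eqref{5-5} by an element of $\Kb$, the assertion follows.
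\end{proof}

\section{Concluding remarks}\label{sec-6}

The weight $q+1$ in Theorem \ref{T-2-2} is the least possible. Indeed, by \eqref{3-3} we have $S_{n,1}(a)S_{n,1}(b)=S_{n,1}(a+b)$ for $a+b\le q$. So products of total weight at most $q$ are given by the ordinary harmonic product. In every weight, the product of two letters as polynomials is again a letter. Hence the $\Kb$-span of all the values $Z(\mathbf w)$ is an algebra containing the MZVs, whatever $\delta$ is.

The condition that $T$ be proper cannot be dropped from Theorem \ref{T-2-3}. If $T$ is a full set of representatives of $\F_Q^\times/\F_q^\times$, then \eqref{3-4} gives $\sum_{s\in T}\zeta(q-1;s)=-\beta$. For $\delta=1$ the set $\{1\}$ is already full, and every letter is balanced.

Lastly, one may vary the definition of MZVs by summing over all elements whose sign lies in a fixed non-empty set $T$. If $T$ is proper, the resulting values are sums over disjoint sets of the values in Theorem \ref{T-2-1}, so they are again linearly independent. The variant in which $T$ is a full set of representatives is not covered by our results.

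\end{document}
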